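\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Hyperbolic $3$-manifolds and $H_3(\SL(2,k))$]{Hyperbolic $3$-manifolds generate the third homology of $\SL(2)$ over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\subset\bC$ be a non-real number field. We prove that every class in $H_3(\SL(2,k),\Z)$ is the difference of the fundamental classes of two closed hyperbolic $3$-manifolds with invariant trace field $k$. In particular these manifolds generate the Bloch group of $k$ over $\Z$, as conjectured by Neumann, and they generate $K_3^{\rm ind}(k)$, torsion included. When $k$ has one complex place, they realize all but finitely many of the volumes allowed by the Bloch group.
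\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\subset\bC$ be a number field not contained in $\R$. A closed oriented $3$-manifold $W$ and a representation $\rho:\pi_1(W)\to\SL(2,k)$ define a class $\rho_*[W]$ in $H_3(\SL(2,k),\Z)$, and every class has this form. We show that geometric representations already account for the whole group.

\begin{theorem}\label{T1}
Every class in $H_3(\SL(2,k),\Z)$ can be written
$$(\rho_+)_*[M_+]-(\rho_-)_*[M_-],$$
where $M_\pm$ are closed connected oriented hyperbolic $3$-manifolds with invariant trace field $k$, and $\rho_\pm:\pi_1(M_\pm)\to\SL(2,k)$ lift their holonomies.
\end{theorem}

Let $\mathcal B(k)$ be the Bloch group of Suslin. The natural maps
$$H_3(\SL(2,k),\Z)\to K_3^{\rm ind}(k)\to\mathcal B(k)$$
are onto (\cite[Lemma 5.1]{HT} and \cite{Su}), and they send the class of a hyperbolic manifold to its Bloch invariant. This gives:

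\begin{corollary}\label{C1}
The groups $K_3^{\rm ind}(k)$ and $\mathcal B(k)$ are generated over $\Z$ by closed hyperbolic $3$-manifolds with invariant trace field $k$.
\end{corollary}

Both questions are raised by Neumann in \cite{Ne}. The statement for $\mathcal B(k)$ modulo torsion is Neumann's conjecture, as formulated in \cite{GTZ} and tested in \cite{GH}. It allows neither denominators nor extensions of $k$. When $k$ has one complex place, arithmetic manifolds give a subgroup of finite index, and Neumann and Yang \cite{NY} treat an example with more places. Theorem \ref{T1} is stronger than the corollary, since $H_3(\SL(2,k),\Z)$ is not finitely generated \cite{Hu}.

The question arises naturally from the gluing equations for $\PGL(3,\bC)$. Their solutions with unipotent boundary holonomy, such as those computed in \cite{BFGKR}, are mostly not geometric, but they have invariants in Bloch groups \cite{BFG,GTZ}. Any such invariant in $\mathcal B(k)$ is thus a difference of two hyperbolic ones over the same field.

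We construct positively oriented solutions of Thurston's equations by gluing the blocks of Costantino and Thurston \cite{CT}, with holonomy in $\SL(2,\mathcal O_S)$. Every homology class is a formal difference of two families of blocks with the same boundary (subsection \ref{proof}). The main task is to complete any such family to a closed manifold. We first complete many copies of it up to a very small boundary (section \ref{almost}), which can be taken in a fixed finite list of shapes (section \ref{descent}). Convexity then gives an exact completion (section \ref{closing}).

The idea of working in an arithmetic quotient of higher rank is Neumann's \cite{Ne}. Matching pairs of pants by equidistribution and correcting the error homologically goes back to Kahn and Markovic \cite{KM1,KM2}, and Lemma \ref{wall} is an analogue of a result of Liu and Markovic \cite{LM}. Making most boundary curves almost parabolic is inspired by Brooks \cite{Br}.

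\section{Blocks and pieces}

\subsection{} Let $G=\SL(2,\bC)$. The polar form of the determinant is given on $G$ by $\langle x,y\rangle=\frac12\tr(xy^{-1})$. The group $G\times G$ acts on matrices by $(g,h)x=gxh^{-1}$, through $\mathrm{SO}(4,\bC)$.

Fix a small $\eps_0>0$. An \emph{edge} is a pair $(x,y)$ in $G$ with $\langle x,y\rangle=-\cosh\ell$, where $|\ell|\le\eps_0$ and $\re\ell\ge0$. We call $\ell$ its \emph{length}. A \emph{face}, resp.\ a \emph{block}, is a triple, resp.\ a quadruple, all of whose pairs are edges. The Gram determinant of a block is close to $-16$. The determinant of its four vertices is therefore close to one of two opposite numbers, and this orients the block.

The lengths of a face or of a positively ordered block can be prescribed freely. By Witt's theorem they determine it up to $G\times G$. A \emph{frame} of a face or block is an element of $G\times G$ whose inverse carries it into a fixed compact set. Perturbations of vertices are always measured in a frame.

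\subsection{Widths} The stabilizer of an edge $(x_1,x_2)$ of length $\ell\ne0$ acts on the orthogonal plane by complex rotations. A face containing this edge is determined by its lengths and an angular coordinate in $\bC/2\pi\Z$. We divide angles by $\ell$, and speak of the \emph{position} of a face and of the \emph{width} $w=\theta/\ell$ of a block of angle $\theta$. Projecting $x_3$ and $x_4$ to the orthogonal plane gives
$$\sin\theta=\sinh\ell\,\sqrt{-\Delta_{1234}}\big/\sqrt{\Delta_{123}\Delta_{124}},$$
where the $\Delta$'s are Gram determinants. So $w$ is a holomorphic function of the six $\ell_{ij}^2$, real at real points. At the origin we find
\begin{equation}\label{dw}
w=1,\qquad \frac{\partial w}{\partial \ell_{34}^2}=\frac18,\qquad \frac{\partial w}{\partial \ell_{ij}^2}=-\frac18\quad(i\le 2<j).
\end{equation}
The \emph{twist} $\tau=(x_1x_2^{-1},x_2^{-1}x_1)$ fixes the edge and shifts positions by $\pm2i$. We replace it by its inverse if necessary to make the sign positive.

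\subsection{} Let $\Lambda$ be a subgroup of $G$ and $\Gamma=\Lambda\times\Lambda$. A \emph{complex} over $\Lambda$ is a finite family of blocks with vertices in $\Lambda$, some of whose faces are matched in pairs by given elements of $\Gamma$, reversing the orientation. The other faces are \emph{free}. The blocks around an edge form either a chain or a cycle, which we develop using the matchings. The edge is called \emph{open} or \emph{closed} accordingly.

The \emph{gap} of an open edge is $2\pi/\ell-\sum w$. A closed edge is \emph{regular}, with twist $n\in\Z$, if $\re\ell>0$, its monodromy is $\tau^n$, and
$$\textstyle\sum w=2\pi/\ell+2in.$$
A \emph{piece} is a complex whose closed edges are regular. A piece over $G$ itself is called a \emph{model}.

\begin{proposition}\label{geom}
A piece over $\Lambda$ without free faces defines a closed oriented hyperbolic $3$-manifold, with a lift of its holonomy to $\Lambda$.
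\end{proposition}

\begin{proof}
Orient the edges. For an edge $(x_i,x_j)$ let $v_{ij}\in\mathbb P^1$ be the attracting fixed point of $x_ix_j^{-1}$, and put $v'_{ij}=x_i^{-1}v_{ij}=x_j^{-1}v_{ij}$. When the six lengths of a block vanish, we may assume that the maps $z\mapsto x_i\bar z$ are the reflections in four mutually tangent planes. The $v_{ij}$ then span a regular ideal octahedron $O$ with alternate faces in these planes, and the $v'_{ij}$ span its mirror image $O'$.

These points depend holomorphically on the lengths. So for any block $O$ and $O'$ are unions of positively oriented ideal tetrahedra. Gluing $O'$ to $O$ by the four maps $x_i$ gives a handlebody with six annular cusps, as in \cite{CT}. It is bounded by four pairs of pants, each made of two ideal triangles that depend only on a face of the block. The piece therefore gives a positively oriented ideal triangulation, with a flat $\Lambda$-bundle and one cusp for each edge.

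Consider the cusp of an edge $(x,y)$. The core of its annuli has holonomy $\gamma=xy^{-1}$ and logarithmic holonomy $\pm2\ell$. The curve going once around the edge through the octahedra $O$ has holonomy $\gamma^{\pm n}$. Subtracting $\pm n$ cores gives a slope with trivial holonomy, whose logarithmic holonomy lies in $2\pi i\Z$.

Each quadrilateral crossed by the second curve contributes $i\ell(w+O(\eps_0))$. Indeed this contribution is holomorphic in the lengths and vanishes with $\ell$, and the quadrilaterals are squares at the origin. There are $O(1/|\ell|)$ of them, so the logarithmic holonomy of the slope is $\pm2\pi i$. The completion is then a closed hyperbolic manifold \cite[Chapter 4]{Th}.
\end{proof}

\subsection{Fundamental classes}\label{class} Fix a representative of each $\Gamma$-orbit of oriented edges. A \emph{framing} of an edge is an orientation together with a coset $\langle\tau\rangle g$, where $g\in\Gamma$ carries the representative to the edge. A regular edge can be framed compatibly in all its blocks. A \emph{framed block} has its six edges framed and its four faces ordered.

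A framing reduces the flat bundle on the corresponding annulus to $\langle\gamma\rangle$. Choose a loop in the $1$-skeleton of $B\Lambda$ for each orbit of edges. For each orbit of ordered faces with framed edges, choose a cellular classifying map of the pair of pants, sending the cuffs to these loops according to the framings. For each orbit of framed blocks, extend these maps to the handlebody, sending the annuli into the loops. This gives a cellular $3$-chain that depends only on the orbit.

In a piece without free faces these maps fit together. They extend over the filling solid tori with values in the loops. Hence \emph{the fundamental class in $H_3(\Lambda)$ is the sum of the chains of the framed blocks}. The argument is topological. It also applies to blocks counted with signs, provided that the edge monodromies are powers of the twists.

\section{Fans}

Fix $\eps>0$, small in terms of $\eps_0$. We write $C_0$ for constants that depend only on $\eps_0$. The next lemma fills a gap while prescribing almost all the new lengths.

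\begin{lemma}\label{fan}
Let $(P,Q,Z)$ and $(P,Q,Z')$ be faces with lengths of modulus at most $2\eps$, and suppose that $(P,Q)$ has length $\ell\ne0$. Let $W$ be a determination of the position of $Z'$ relative to $Z$. Let $0\le\lambda\le\lambda'\le\eps$ and $0<\rho\le\eps^{10}$, and assume $\re W\ge C_0\log(1/\rho)$. There is a model, called a \emph{fan}, with the following properties.
\begin{enumerate}
\item It contains a chain of $m$ blocks $(P,Q,R_{j-1},R_j)$ from $R_0=Z$ to $R_m=\tau^nZ'$, of total width $W+2in$, with $m$ comparable to $\re W$. If $|\im W|\le\re W$ then $|n|\le m$. If $|\im W|\le50$ and $|\im\ell^2|\re W\le1$ then $n=0$.
\item At most $m/20$ of the $R_j$, at least five steps from each other and from the ends, are \emph{digits}. For a digit $R$, the edges $(P,R)$ and $(Q,R)$ are closed by further chains of blocks. The second has no twist, and the twist of the first is at most a quarter of its valence. These chains have at most $C_0\rho^{-1/2}$ blocks in all.
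\item The other new edges are open and have length $\lambda$, except for one \emph{special} edge $(R_{j-1},R_j)$, away from the digits and the ends, whose squared length is $\lambda'^2+O(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reserve $M=C_0+\lceil\log_2(1/\rho)\rceil$ digits. Give their edges to $P$ and $Q$ length $0$ for the moment, and give the special edge length $\lambda'$. Adding a block to the chain adds $1+O(\eps^2)$ to its width, with imaginary part $O(|\im\ell^2|)$. So we can choose $m$ and $n$ as in (1) so that the excess $r_0=\sum w-W-2in$ satisfies $1000\le\re r_0\le1002$ and $|\im r_0|\le100$.

Suppose that we close $(P,R)$ and $(Q,R)$ with valences $D$ and $D'$ and twists $n'$ and $0$. Their lengths $a$ and $b$ must solve
$$a=2\pi\big/\big(\textstyle\sum w-2in'\big),\qquad b=2\pi\big/\textstyle\sum w,$$
where the two sums are $D(1+O(\eps_0^2))$ and $D'(1+O(\eps_0^2))$. For large $D$ and $D'$ this system is a contraction in $(a,b)$. By \eqref{dw}, its solution lowers the excess by $\frac14(a^2+b^2)(1+O(\eps_0^2))$.

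Take $D'$ close to $100D$. We find a constant $u_0>0$ such that, for any $u$ with $|\arg u|\le\pi/6$ and $|u|\le u_0$, a digit can lower the excess by $u$ up to an error $|u|/100$. Moreover $D=O(|u|^{-1/2})$ and $|n'|\le D/4$. Different digits lie in different blocks and do not interact.

Now choose a sequence of targets. The first ones are equally spaced on the segment from $r_0$ to $u_0$, at intervals of about $u_0/2$. The next ones are $u_0/2,u_0/4,\dots$, down to the order of $\rho$. Use the $j$-th digit to move the current excess to the $j$-th target, up to one percent of the move. All these moves are in the allowed range.

The last excess is $O(\rho)$, and by \eqref{dw} we remove it by changing the special length. The lengths now determine the vertices one after another. The chains close up because their total widths are correct.
\end{proof}

\subsection{Rounds} Consider a piece whose open edges have $|\ell|\le2\eps$ and gaps with real part at least $C_0\log(1/\rho)+10$. A \emph{round} with parameters $(\lambda,\lambda',\rho)$ has two steps. On each free face we glue a block with a new vertex, its \emph{apex}, and three new lengths $\lambda$. We then close each old open edge with a fan. Each new open edge lies in at most three blocks.

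When a chain has twist $n$ no larger than its number of blocks, we change charts so that the twist is spread out: it appears as $\tau^{\pm1}$ on $|n|$ of the matchings. For digits we use matchings away from the ends of the chain.

If $\Lambda$ is dense, we replace the new vertices by nearby elements of $\Lambda$ and recompute the twists. The monodromies are still powers of the twists, so the closed edges remain regular by continuity.

An edge is \emph{standard} if $|\ell-\eps|<\eps^2$. A piece is \emph{standard} if its open edges are standard and lie in at most ten blocks each. A \emph{standard round} has parameters $(\eps,\eps,\eps^{10})$. It produces a standard piece. When applied to a standard piece, it closes the old edges without twist. We put $m_0=C_0\log(\eps^{-10})+20$ and take $\eps$ so small that $10m_0\le1/\eps$.

\section{The arithmetic group}

\subsection{} Let $S$ be a finite set of places of $k$. We assume that it contains the archimedean places, the places above $2$ and $3$, and thirteen finite places $w_0,\dots,w_{12}$. From now on $\Lambda=\SL(2,\mathcal O_S)$, and $C$ denotes constants depending on $k$, $S$ and $\eps$. The group $\Lambda$ is a lattice in
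$$\bG=\prod_{v\in S}\SL(2,k_v)=G\times H,$$
where $G$ is the factor of the given embedding. By strong approximation \cite{PR}, $\Lambda$ is dense in the product of all factors but any one. It is generated by elementary matrices \cite{Va}, so it is perfect, since $6$ is invertible.

Let $K\subset H$ be the standard maximal compact subgroup. Then $X=H/K$ is a product of hyperbolic spaces and trees. We write $|g|$ for the displacement of the base point by $g$. Give $Y=\Lambda\backslash\bG$ volume one. The \emph{depth} of $y\in\bG$ is the positive part of
$$-\log\min_{0\ne\xi\in\mathcal O_S^2}\prod_{v\in S}\|y_v^{-1}\xi\|_v.$$
We use the following facts from reduction theory. Sets of bounded depth are compact in $Y$. The set of depth greater than $D$ has volume at most $Ce^{-D/C}$. Right multiplication by $g$ changes the depth by at most $C(|g|+1)$. The injectivity radius at depth $D$ is at least $e^{-C(D+1)}$. (Small balls at a finite place are congruence subgroups.)

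For a finite place $w\in S$ with uniformizer $\pi$, let $\nu_w^s$ be the uniform probability measure on $K_w\,\mathrm{diag}(\pi^s,\pi^{-s})K_w$. It acts on the functions of mean zero in $L^2(Y)$ with norm at most $Ce^{-s/C}$ \cite{GJ,COU}.

Fix a smooth, compactly supported, bi-$K$-invariant probability density $\kappa$ on $H$, which is Haar measure on $K_v$ at the finite places. Let $\nu^s$ be obtained from $\kappa$ by replacing its factor at $w_0$ with $\nu_{w_0}^s$.

A \emph{centre} is a pair $\omega=(p,q)\in H\times H$. Distances between centres are measured in $X\times X$. The \emph{cost} of $x\in\Lambda$ at $\omega$ is $|p^{-1}xq|$. Together with a frame $(g,h)$, a centre defines two points $(g,p)$ and $(h,q)$ of $Y$. Its depth is the larger of their depths.

\begin{lemma}\label{equi}
Let $y,y'\in\bG$ have depth at most $D$, with $D\ge1$.
\begin{enumerate}
\item If $u$ is uniform in the ball of radius $r<1$ and $c$ has law $\nu_w^s$, the law of $\Lambda yuc$ is within $r^{-C}e^{CD-s/C}$ of Haar measure in total variation.
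\item If $\psi$ is a Lipschitz function supported in the unit ball of $G$, then
$$\Big|\sum_{b\in\Lambda}(\psi\otimes\nu^s)(y^{-1}by')-\int\psi\Big|\le\|\psi\|_{\rm Lip}\,e^{CD-s/C}.$$
\item If the vertices of a face over $\Lambda$ have cost at most $L$ at $\omega$, then $\omega$ has depth at most $C(L+1)$ in a frame of this face.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of $\Lambda yu$ has a density of $L^2$-norm at most $r^{-C}e^{CD}$, and (1) follows from the spectral gap.

For (2), average $y$ and $y'$ over balls of radius $r$. The sum becomes a matrix coefficient of convolution by $\psi\otimes\nu^s$, to which the spectral gap applies. The averaging changes the sum by at most $r\|\psi\|_{\rm Lip}$ times the averaged sum for a fixed majorant. Take $r=e^{-s/C}$.

For (3), let $y=(g,p)$, $a=x_ix_j^{-1}$ and $\xi\in\mathcal O_S^2$. The $S$-integer $\det(\xi,a\xi)$ has norm at most $e^{C(L+1)}\prod_v\|y_v^{-1}\xi\|_v^2$. If the depth is too large, it vanishes for the shortest $\xi$ and all $i,j$. This is impossible, since a face has nonzero Gram determinant and so the $a$'s have no common eigenvector. The same argument applies to $(h,q)$.
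\end{proof}

By (2), a vertex of a model can be approximated within $r$ by an element of $\Lambda$ of cost $O(D+\log(1/r))$ at any given centre of depth $D$.

\subsection{Size}\label{size} A piece has \emph{size} at most $L$ if its blocks can be given centres with two properties. First, the vertices of each block have cost at most $L$. Second, around each edge the developed centres lie within $L$ of points $\tau^{k_j}\omega$, where $|k_{j+1}-k_j|\le L$, and where all $k_j$ vanish if the edge is open or has no twist.

A standard piece has \emph{boundary size} at most $L$ if its free faces can be given centres at which their vertices have cost at most $L$, the centres of adjacent free faces being within $L$ of each other.

Apply a round to a piece of size at most $L$ whose gaps satisfy $|\im W|\le\re W$. Suppose that $\rho$, the precision of the approximation, and the moduli of the old open lengths are at least $e^{-L}$. \emph{Then the result can be chosen of size at most $CL$.}

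Indeed, give each new block the centre of the block to which it is attached, shifted at each twisted matching. Each shift has length $O(L)$. After undoing the twists, the new frames are obtained from old ones by rotations about edges of length at least $e^{-CL}$, so they have moved by $O(L)$. All depths are therefore $O(L)$, and so are the costs of the new vertices.

\section{Walls}

\subsection{} A \emph{wall} is a finite connected family of oriented faces over $\Lambda$ with standard edges, in which all edges but one are matched in pairs by elements of $\Gamma$ reversing their orientation. We require that the relative position of two matched faces have real part between one quarter and three quarters of the full turn $\re(2\pi/\ell)$. In a \emph{closed wall} all edges are matched.

\begin{lemma}\label{wall}
Let $Z$ be a face over $\Lambda$ with standard edges. Any edge of $Z$ is the unmatched edge of a wall containing $Z$. There also exist closed walls.
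\end{lemma}

\begin{proof}
Orbits of oriented edges $(x,y)$ are conjugacy classes of elements $\gamma=xy^{-1}$. Let $\mathcal U\subset G$ be the connected open set of elements whose length $\ell$ is standard with $\im\ell>0$. Call $\gamma\in\Lambda\cap\mathcal U$ \emph{good} if $|\tr\gamma|>1$ at $w_1$ and at $w_2$. Given finitely many $g_j\in\Lambda$, strong approximation gives a set of $b\in\Lambda$, dense in $G$, for which all the $g_jb$ satisfy this last condition. We call such a choice generic.

\emph{The stabilizer of a good edge can move a face by between one quarter and three quarters of a turn.} The centralizer of $\gamma$ is split at three places, so its $S$-integral points have rank at least $3$. An element with eigenvalue $\mu$ moves positions by a real part which is trivial modulo a full turn exactly when $\mu^2\in\exp(\R\ell)$.

If this always happened, there would be $\Q$-independent real numbers $t_1,t_2,t_3$ with all $e^{t_j\ell}$ and $e^{t_j\bar\ell}$ algebraic. As $\ell$ and $\bar\ell$ are $\Q$-independent, this contradicts the six exponentials theorem \cite{La}. The real parts therefore form a nontrivial subgroup of the circle, which proves the claim. A face with good edges and its opposite now give a closed wall.

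\emph{Every good edge bounds.} Let $\Omega$ be the abelian group generated by the conjugacy classes $[a]$ of good elements, with the relations $[a^{-1}]=-[a]$, and $[ab]=[a]+[b]$ whenever $a$, $b$ and $ab$ are good. We show that $\Omega=0$.

Given $A\in\mathcal U$, choose $B\in\mathcal U$ with $AB\in\mathcal U$. For $u\in\Lambda$ near $1$, and generic $a$ near $A$ and $b$ near $B$, we have
$$[au]+[b]=[aub]=[a]+[ub].$$
So $\varphi(u)=[au]-[a]$ does not depend on $a$, and $\varphi(uu')=\varphi(u)+\varphi(u')$ near $1$. Since $\Lambda$ is dense in the simply connected group $G$, subdividing paths and homotopies extends $\varphi$ to a homomorphism on $\Lambda$. It vanishes because $\Lambda$ is perfect. Hence $[a]$ is locally constant on $\mathcal U$, and so constant. The relation $[ab]=[a]+[b]$ forces this constant to be zero.

Finally, attach to the two other edges of $Z$ two faces in the opposite position, whose new edges are good. Each of these four good edges bounds a family of oriented faces with good edges. Match all the good edges, and correct the positions using the first claim. Keep the component of $Z$.
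\end{proof}

\subsection{Switching}\label{switch} We \emph{thicken} a wall by gluing a block on both sides of each face and closing each matched edge with two fans, using the parameters of a standard round. This gives a standard piece in which the unmatched edge is open.

Take copies of a thickened wall indexed by a set $I$, and a permutation $\pi$ of $I$. We \emph{switch} by matching, at every face of the wall, the positive side of copy $j$ with the negative side of copy $\pi(j)$. The cycle of a matched edge crosses the wall twice, in opposite directions, so this edge remains regular. The chain of the unmatched edge crosses the wall once. No other edge is affected.

Two free faces with standard edges can be joined by a chain of three blocks with standard edges, after moving one of them by $\Gamma$. Indeed such a chain exists over $G$, and $\Gamma$ is dense. Fix a thickened closed wall and join its two sides in this way. We call the result the \emph{tag}. By strong approximation at a split prime outside $S$, we may assume that the tag has an edge for which $\tr(\gamma^2)$ generates $k$.

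\subsection{Marks} Fix a representative $Z$ of each $\Gamma$-orbit of standard faces with a distinguished oriented edge. For each $Z$ fix a thickened wall as in Lemma \ref{wall}, joined to a copy of the tag away from that edge. Fix also framings of all its edges.

A \emph{mark} on an edge is a representative $Z$ together with a coset $\langle\tau\rangle g$, where $g\in\Gamma$ carries the distinguished edge of $Z$ to the given one. A \emph{marked piece} is a standard piece with a mark on each open edge. We require the real parts of the positions of $gZ$ and of the chain of blocks to stay at least $m_0$ apart, modulo a full turn.

A \emph{port} is the $\Gamma$-orbit of an oriented face with three marks. Reversing the orientation gives the opposite port. The sum $v(t)$ of the ports of the free faces of a marked piece $t$ lies in a free abelian group.

Given $t$, glue a block on each free face. At each open edge of $t$, place the thickened wall given by its mark and close the edge with two fans, one on each side of the wall. We get a standard piece $t^+\supset t$.

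\section{Descent}\label{descent}

\begin{proposition}\label{desc}
There is a constant $L_*$ with the following property. A standard piece with $F$ free faces and boundary size at most $L$, where $L\ge2$, is contained in a standard piece with at most $L^CF$ free faces and boundary size at most $L_*$.
\end{proposition}

\begin{proof}
A standard round multiplies the number of free faces by at most a constant. So it suffices to halve a large $L$ in a bounded number of rounds. After a first round we may assume that adjacent free faces are distinct.

A \emph{corner} is a free face together with one of its vertices $x$. If $(p,q)$ is the centre of the face, give the corner the centre $(xq,q)$, at which $x$ has cost zero. Colour the corners with the places $w_1,\dots,w_{12}$ so that the six corners of two adjacent faces have distinct colours. For each corner, of colour $w$, replace $q$ by $qc$. Here the $c$'s are independent, of law $\nu_w^s$, with $s=C_1L$ and $C_1$ large.

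For a probability vector $\mu$ on the corners of two adjacent faces, let $\Psi(\mu)\in X\times X$ be the barycentre of their centres \cite{St}. The map $\Psi$ is $CL$-Lipschitz. A vertex $x$ has cost zero at $\Psi(\mu)$ if $\mu$ is carried by corners at $x$.

\emph{The $c$'s can be chosen so that all the $\Psi(\mu)$ have depth $O(\log L)$.} Barycentres are computed factor by factor. In the tree given by the colour of a corner, the barycentre lies either on the random segment or in the subtree spanned by the unperturbed points. This subtree has $O(L)$ vertices. For a corner of weight at least $1/6$, the barycentre lies on the random segment, at distance at least $s/7$ from its origin.

So, up to a bounded distance, the points of $Y$ given by the $\Psi(\mu)$ belong to a list of $L^C$ random points. Each is obtained from a fixed point of depth $O(L)$ by independent random moves in the trees, one of which has length at least $s/7$. By Lemma \ref{equi}(1), such a point has depth greater than $D$ with probability at most $Ce^{-D/C}+e^{CL-s/C}$.

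For $C_1$ large and $D=C\log L$, a given pair of adjacent faces therefore fails with arbitrarily small probability. This event is independent of all but a bounded number of the others. The Lov\'asz local lemma \cite{EL} proves the claim.

We now perform standard rounds and attach a parameter $\mu$ to each corner. An apex gets the average of the parameters of its face. Along a fan around $(P,Q)$, the parameters of $P$, $Q$ and $R_j$ move linearly from their values at one end to their values at the other, pausing near the ends and near the digits. A digit $R$, and the vertices of the chain around $(P,R)$, get the current parameter of $P$. The vertices of the chain around $(Q,R)$ get the parameter that $R$ would otherwise have had. By induction, the parameters of two adjacent faces are always carried by two adjacent original faces.

Let $a$ be the largest distance between two parameters of a face. Let $b$ be the largest distance between the parameters of one vertex in two adjacent faces. A fan has more than $1/\eps$ steps, so a round replaces $a+b$ by at most
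$$\tfrac23a+O(\eps)(a+b)\le\tfrac34(a+b).$$

Frames move by a bounded amount in each round. So each new vertex can be chosen of cost $O(\log L)$ at the centre $\Psi(\mu)$ given by its parameter. The only twisted chains are those around the edges $(P,R)$. Their twisted matchings separate faces with a single parameter, at which both $P$ and $R$ have cost $O(\log L)$. They therefore only introduce errors $O(\log L)$ in the centres, which each later round multiplies by at most a constant.

After $r$ rounds the boundary size is at most $CL(3/4)^r+C(r)\log L$. For a suitable fixed $r$ and large $L$, this is less than $L/2$.
\end{proof}

\section{Almost closed pieces}\label{almost}

\begin{proposition}\label{small}
Let $t$ be a standard piece and $\delta>0$. For some $N\ge1$ there is a standard piece of boundary size at most $L_*$ which contains $N$ disjoint copies of $t$ and has at most $\delta N$ free faces.
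\end{proposition}

The proof occupies this section. Constants may now depend on $t$. We use a parameter $\sigma\to0$. We call a quantity \emph{polynomial} if it is at most $\sigma^{-C}$, and \emph{polylogarithmic} if it is at most $(\log1/\sigma)^C$.

\subsection{The pad} We first surround $t$ by a piece whose open edges are very short and almost real. Put $\sigma_j=\eps^{2^j}$. For $j=1,2,\dots$ perform a round with parameters $(\sigma_j,\sigma_j,\sigma_j^{10})$, approximating within $\sigma_j^{100}$. The gaps at this stage are close to $2\pi/\sigma_{j-1}$, so Lemma \ref{fan} applies without twist. The $j$-th round multiplies the number of blocks by at most $\sigma_j^{-6}$.

Stop at $\sigma=\sigma_j$ with $j$ large. The resulting piece $K_1$ has at most $\sigma^{-13}$ blocks, and polylogarithmic size by \ref{size}. It has $O(\sigma^{-6})$ special edges, so its open edges satisfy $\sum|\ell-\sigma|\le\sigma^2$.

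Next perform a round with parameters $(0,\sigma^{30},\sigma^{80})$, without approximating. This gives a model $K_2$ with at most $\sigma^{-54}$ blocks. Call \emph{frozen} the vertices of $K_1$ and the digits of this round. All other vertices, present and future, are \emph{mobile}. Each free face of $K_2$ has exactly one frozen vertex. The mobile vertices of $K_2$ have degree at most $6$ on its boundary, and both ends of a special edge are mobile.

Finally glue a block on each free face of $K_2$, and close each edge of length zero, without twist, by a chain of $m=\lceil\sigma^{-200}\rceil$ blocks. Give the new open edges a length $\lambda_*=\sigma^A$, with a large constant $A$ to be chosen.

The other lengths have to be readjusted. For given special lengths, the equations $\ell=2\pi/(\sum w-2in)$ at the digit edges of $K_2$ and at the newly closed edges define a contraction. At its fixed point the newly closed edges have length $O(1/m)$, and the digit edges have changed by $O(1/m)$. The total widths at the edges of $K_1$, and their derivatives with respect to the squared special lengths, change by $O(\sigma^{-54}/m)$. By \eqref{dw} we restore these widths by changing the squared special lengths by $O(\sigma^{80})$.

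Approximate the new vertices in $\Lambda$ within $\eta$, a fixed power of $\sigma$ so small that lengths move by less than $\lambda_*^5$. We call the result the \emph{pad}. It has a polynomial number of blocks, independent of $A$. By the argument of \ref{size}, it has polylogarithmic size $L$.

Its boundary $\Sigma$ is a simplicial surface. No vertex of $\Sigma$ is adjacent to two frozen vertices, and no two frozen vertices are adjacent. A mobile vertex lies on no twisted edge and its link is a disc. It can therefore be moved to any nearby element of $\Lambda$ without changing the matchings.

For an open edge in a block, put
$$e=|\ell|^{1/2}+|\arg\ell|+|\im w|.$$
There are $O(\sigma^{-13})$ special edges. Each has $|\ell|=O(\sigma^{30})$ and $|\arg\ell|=O(\sigma^{20})$. The imaginary parts of their widths add up to $O(\sigma^2)$, by the bound on $\sum|\ell-\sigma|$. There are $O(\sigma^{-54}m)$ other open edges. They have $|\im w|=O(m^{-2})$, or $O(\sigma^{80})$ next to a special edge. So for $A$ large
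\begin{equation}\label{esum}
\textstyle\sum e=O(\sigma).
\end{equation}

\subsection{} We want to glue many copies of the pad to auxiliary blocks with very short edges. The centres must not drift as we go around an edge. To arrange this, we first fill $\Sigma$ at the places of $H$ alone.

A \emph{frozen point} is an element of $H$ and a \emph{mobile point} is a centre. Points carry labels, and $H\times H$ acts on them. We consider integral chains of orbits of ordered tuples of points, at most one of which is frozen. The diameter of a tuple is the largest of the distances and costs involved. Replace each mobile vertex of the pad by the centre of one of its blocks. Then $\Sigma$ becomes a $2$-cycle.

\begin{lemma}\label{chain}
We have $\Sigma=\partial\cK$, where $\cK$ has a polynomial number of simplices, all of polylogarithmic diameter. The vertices of $\Sigma$ in any one simplex of $\cK$ form a simplex of $\Sigma$.
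\end{lemma}

\begin{proof}
Put a mobile point in each block, inner face and closed edge of the pad, and subdivide, leaving $\Sigma$ intact. This gives the required chain except at the twisted edges $(P,Q)$. There, by the definition of size, we can take the midpoint in each block among the $\tau^j\omega$, where $\omega$ has the form $(Pq,q)$. It has to jump by $\tau^{\pm1}$ a polynomial number of times. Up to the boundary of a bounded cone, each jump leaves the cycle
$$T=(P,\omega,\tau\omega)-(Q,\omega,\tau\omega)$$
or its opposite.

Normalize so that $P=1$, $\omega=(1,1)$, $Q=\gamma^{-1}$ and $\tau=(\gamma,\gamma)$. Decomposing $\gamma$ into elementary matrices, we write it as a product of a fixed number $g$ of commutators of elements of displacement $O(|\gamma|+1)$. So it suffices to fill $T$ when $H$ is replaced by the free group $F$ of rank $2g$, and $\gamma$ by the standard product of commutators. One filling there specializes to a filling of bounded length and diameter $O(|\gamma|+1)$.

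The stabilizer of $P$ in $F\times F$ is the diagonal, and $\tau$ lies in its commutator subgroup. So $(\omega,\tau\omega)$ bounds a $2$-chain $f_P$ in its bar complex. Coning from $P$ shows that $f_P$ is homologous to $(P,\omega,\tau\omega)$. Conjugation by $(1,\gamma)$ fixes $\tau$ and turns $f_P$ into a similar chain $f_Q$ for $Q$.

Thus $T$ is homologous to the cycle $f_P-f_Q$ of the group $F\times F$. This cycle vanishes in the abelianization, and $H_2(F\times F)=F^{\rm ab}\otimes F^{\rm ab}$ injects into the $H_2$ of the abelianization. So it is a boundary.
\end{proof}

\subsection{Random centres} Choose polylogarithmic integers
$$L+\log(1/\sigma)\ll s_0\ll s_1\ll s_2\ll s_3,$$
each a large constant multiple of the previous one. We call \emph{negligible} a quantity which is $O(e^{-s_0})$.

Colour the mobile vertices of $K_2$ with $w_1,\dots,w_7$, so that vertices adjacent in $K_2$ have distinct colours. The stars in $\Sigma$ of two vertices of the same colour are then disjoint. Colour the faces around each frozen vertex of $\Sigma$ with $w_8,w_9,w_{10}$, so that adjacent faces have distinct colours. Every face of $\Sigma$ is either coloured or in the star of a coloured vertex. We make the following independent random choices.

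\begin{itemize}
\item For a vertex of colour $w$ and centre $(p,q)$, replace the $w$-components of the centres of all vertices in its star by $(pc,qc')$. Here $c$ and $c'$ have law $\nu_w^{s_2}$.
\item For a face of colour $w$ with frozen vertex $x$, let $(p,q)$ be the centre of one of its mobile vertices. Replace the $w$-components of both its centres by $(xqcn,qc)$. Here $c$ has law $\nu_w^{s_1}$ and $n$ has law $\nu_w^{s_2}$.
\end{itemize}
Finally, in the pad and in each simplex of $\cK$, multiply every centre on the right by an independent element of law $\kappa\times\kappa$. We now regard $\Sigma$ and $\cK$ as chains of probability laws on orbits. The relation $\Sigma=\partial\cK$ still holds.

Let $E_w$ be the operator that forgets the $w$-components of a tuple and replaces them by independent ones. The new centres are uniform in $K_w\times K_w$, and the new frozen point has law $\nu_w^{s_2}$. The operators $E_w$ commute with each other and with $\partial$. By construction each face $f$ of $\Sigma$ satisfies $E_wf=f$ for at least one $w\in\{w_1,\dots,w_{10}\}$. Hence $\prod_w(1-E_w)\Sigma=0$, and
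\begin{equation}\label{incl}
\Sigma=\partial\cK',\qquad \cK'=\sum_{I\ne\emptyset}(-1)^{|I|+1}\prod_{w\in I}E_w\,\cK.
\end{equation}

\subsection{Cells} Move each mobile vertex $b$ of the pad at random in $G$, according to a bump density $\psi_b$ of radius $\eta$. The Gram entries of each face of $\Sigma$ then have a Lipschitz density, with polynomial bounds.

Turn each simplex of $-\cK'$ into a random block, ordered positively or negatively according to its sign. Its edges belonging to $\Sigma$ get the joint law of Gram entries that they have in the pad. Its other edges get independent bump laws of radius $\eta$ about $-\cosh\lambda_*$. A special edge occurs in a bounded number of these blocks. So we can fix $A$ such that \eqref{esum} remains true with all these blocks included.

We need one more kind of cell. The \emph{cutter} on a face $(x_1,x_2,x_3)$ consists of a block $(x_1,x_2,x_3,z)$ and three blocks $(x_i,x_j,z,z_{ij})$. Its new Gram entries get independent bump laws of radius $\eta$ about $-\cosh\eps$. The new vertices are mobile. The centre of $z_{ij}$ is that of the first mobile vertex among $x_i,x_j$, multiplied by $\kappa\times\kappa$, and the centre of $z$ is chosen likewise. We call the faces $(x_i,x_j,z_{ij})$ \emph{private}. Each contains only one of the original edges.

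Each of these blocks, cutters and faces is now a random $\bG\times\bG$-orbit of configurations. In a configuration, a frozen vertex is an element of $\bG$, and a mobile vertex is an element of $G$ together with a centre. We call this its \emph{abstract law}.

\begin{lemma}\label{match}
The pad, the blocks and the cutters can be realized as random pieces over $\Lambda$, with centres at their mobile vertices, such that the following holds. All costs are $O(s_3)$, and the Gram entries stay in the supports prescribed above. Up to a negligible error in total variation, the law of the $\Gamma$-orbit of a face with its centres depends only on its abstract law.
\end{lemma}

\begin{proof}
We first lift each abstract law to a law on $\Gamma$-orbits, keeping the mobile vertices in $G$. If there is no frozen vertex, we act on a representative by a Haar-random $(y,y')\in Y\times Y$. If there is one, we take a representative in which it equals $1$, and act by $(y,y)$ with $y$ Haar-random in $Y$. The result does not depend on the representative.

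Choose representatives whose $G$-components have a Lipschitz density with polynomial bounds, and whose centres, before the random choices, are within $L^C$ of the origin. We may assume that $s_0$ exceeds this bound by a large factor. We claim that the law of the mobile part changes negligibly in the following two cases.
\begin{enumerate}
\item[(a)] We act by $(u,u')$, with $u$ and $u'$ in the ball of radius $e^{-Cs_1}$.
\item[(b)] The configuration is a face of $\Sigma$ with a frozen vertex, and we act by $(u,u)$, with $u$ in the ball of radius $e^{-Cs_0}$.
\end{enumerate}

At the archimedean places this follows from the Lipschitz bounds. At the finite places the law does not change at all. Indeed the centres coming from one random choice coincide before multiplication by $\kappa\times\kappa$, by the last assertion of Lemma \ref{chain}. For unmodified centres and for centres $(pc,qc')$, the perturbation is absorbed by left $K$-invariance.

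For a centre $(xqcn,qc)$, the perturbation replaces it by $(xqk_1cn,qk_2c)$, with $k_1$ and $k_2$ in $K$. In case (a), $c^{-1}k_2^{-1}k_1c$ lies in $K$ and is absorbed by $n$. In case (b), $x$ is the frozen vertex of the face, since no vertex is adjacent to two frozen ones, and so $k_1=k_2$. This proves the claim.

\emph{Lifting commutes with taking faces, up to a negligible error.} Forgetting a mobile vertex causes no error. Suppose that we forget the frozen vertex of a block or cutter. By \eqref{incl} its law is fixed by some $E_w$. So by (a) the remaining vertices are acted on by $(yun,y)$, where $u$ is uniform in a small ball and $n$ has law $\nu_w^{s_2}$. Outside a negligible set, $y$ has depth $O(s_0)$. As $s_2\gg s_1$, Lemma \ref{equi}(1) shows that $(yun,y)$ is Haar-distributed up to a negligible error.

\emph{The faces of the pad have their lifted laws, up to a negligible error.} Consider a face with a frozen vertex, normalized to be $1$. It is obtained from an independent representative by acting with $(y_0c,y_0c)$. Here $y_0$ is fixed and of depth $O(s_0)$, and $c$ has law $\nu_w^{s_1}$. By (b) we may replace $y_0$ by $y_0u$, and Lemma \ref{equi}(1) applies since $s_1\gg s_0$. For a face without a frozen vertex we argue in the same way with $(y_0uc,y_0'u'c')$, using (a) and $s_2\gg s_1$.

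It remains to put the mobile vertices in $\Lambda$. Let $\Phi$ be the density of one of these laws with respect to Haar measure in the mobile vertices. Its \emph{rounding} gives a configuration with mobile vertices $b\in\Lambda$, of centres $(p_b,q_b)$, the weight
$$\Phi\cdot\prod_b\nu^{s_3}(p_b^{-1}bq_b).$$
We discard the configurations with a centre of depth greater than $Cs_2$. They had negligible probability under $\Phi$.

Replace $\Phi$ by its supremum or infimum over perturbations of size $e^{-s_2}$ of the mobile vertices. By the Lipschitz bounds this changes it negligibly in $L^1$. The same is then true for the modulus of the difference of two such densities. As $s_3\gg s_2$, Lemma \ref{equi}(2) and a partition of unity show that summing over a mobile vertex is the same as integrating over it, up to a negligible error. So, up to negligible errors, rounding preserves the total mass, commutes with taking faces, and preserves negligible differences.

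We realize the blocks and cutters by their normalized roundings. In the pad we choose the mobile vertices independently, given the centres, with probabilities proportional to $\psi_b(b)\,\nu^{s_3}(p_b^{-1}bq_b)$. All centres there have depth $O(s_2)$, so the normalizing factors are negligibly close to $1$. Each face of the pad thus has the rounding of its lifted law, up to a negligible error.
\end{proof}

\subsection{The pattern} By \eqref{incl}, the faces of the pad and of the blocks of $-\cK'$ can be paired so that paired faces have the same abstract law and opposite orientations. This gives a finite graph of cells, in which the short edges run through cycles. Pass to a finite cover of this graph in which every such cycle has at least $\lambda_*^{-2}$ steps. Let $d$ be its degree. The sum of $e$ over all steps is $O(d\sigma)$. In this subsection we compute with the central values of the lengths. The random fluctuations change each gap by $o(1)$.

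Choose a set of paired faces that meets every run of $\lceil|\ell|^{-1/2}\rceil$ consecutive steps in every cycle of length parameter $\ell$. We need only $O(d\sigma)$ of them. At each, insert a cutter on both sides and pair the corresponding private faces. The new standard edges lie in at most three blocks. Each cycle now crosses a private face every $O(|\ell|^{-1/2})$ steps. By unpairing private faces we can cut one cycle without cutting any other.

Cut each cycle greedily at private faces, making each chain as long as possible subject to its gap $W$ satisfying
\begin{equation}\label{gap}
\re W\ge2|\im W|+m_0.
\end{equation}
Every chain except the last one in a cycle has at least $c/|\ell|$ steps, for a constant $c>0$. Its gap satisfies $\re W\le2|\im W|+O(|\ell|^{-1/2})$. Moreover $|\im W|$ is at most a constant times the sum of $|\arg\ell|+|\im w|$ along the chain, to which a cutter contributes $O(1)$. The last chain has gap $O(1/\lambda_*)$, which is small compared with the sum of $e$ along its cycle. Therefore
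$$\textstyle\sum\re W=O(d\sigma),$$
the sum being over all open edges of the pattern. Since widths are almost real, \eqref{gap} also holds for every subchain.

\subsection{Proof of Proposition \ref{small}} The \emph{type} of a face over $\Lambda$ is its $\Gamma$-orbit, together with its centres recorded up to distance $\lambda_*^2$. Take $N_0$ realizations of each cell of the pattern, with $N_0$ so large that the empirical laws of types are negligibly close to those of Lemma \ref{match}. For each pair of faces of the pattern, match realizations of the same type as far as possible. Only a negligible proportion remains unmatched.

We obtain a piece with $N=dN_0$ pads, whose only closed edges lie inside the pads. Each unmatched face breaks three chains and adds $O(1/\lambda_*)$ to the sum of the gaps. So this sum is still $O(N\sigma)$.

Every edge of these cells which is open in its cell has a mobile vertex. The centre of this vertex moves by less than $1$ along a chain, since a chain has $O(1/\lambda_*)$ steps. So the piece has polylogarithmic size.

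By \eqref{gap} and \ref{size}, a standard round now gives a standard piece with $O(N\sigma)$ free faces and polylogarithmic boundary size. By Proposition \ref{desc}, it lies in a standard piece of boundary size at most $L_*$ with at most $N\sigma(\log1/\sigma)^C$ free faces. Take $\sigma$ small. \qed

\section{Closing up}\label{closing}

\begin{theorem}\label{T2}
Let $t$ be a marked piece. There is a complex $t^c$ with the following property. For every marked piece $t'$ with $v(t')=v(t)$, the blocks of $t'$ and $t^c$ can be assembled into a connected piece without free faces that contains the tag. The framed blocks coming from $t^c$ can be taken independent of $t'$.
\end{theorem}

\begin{proof}
Consider a standard piece of boundary size at most $L_*$. By Lemma \ref{equi}, its open edges can be marked, about half a turn from their blocks, with faces of bounded cost. Sets of bounded depth are compact in $Y$, so the resulting ports belong to a fixed finite set. Let $V$ be the $\Q$-span of the vectors $v(s)$ of the marked pieces $s$ with ports in this set. Choose such pieces $s_1,\dots,s_r$ whose vectors form a basis of $V$.

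Apply Proposition \ref{small} to $s_j^+$, and mark the resulting piece $B_j$ in this way. Remove from it the $N_j$ copies of $s_j$. What remains is a \emph{punctured piece}, with boundary vector
$$v(B_j)-N_jv(s_j).$$
Here $v(B_j)/N_j$ is an arbitrarily small element of $V$. These $r$ vectors and the $v(s_j)$ therefore span $V$ as a convex cone.

Similarly, embed $t^+$ in a marked piece $B$ with $v(B)\in V$, and remove one copy of $t$. A positive multiple of $-v(B)$ is the vector of a family of marked and punctured pieces. Adding further intact copies of $B$, we obtain a family $t^c$ of marked and punctured pieces with total vector $-v(t)$.

The free faces of $t'\sqcup t^c$ can now be matched in pairs of opposite ports. Follow one of the edges closed in this way. Its mark is preserved along the cycle, and the real part of the position increases. The chains of marked pieces never pass the mark. The chains around the punctures pass it exactly once, through the thickened wall that the mark prescribes. So the cycle crosses a copy of this wall once in every turn. Between two consecutive crossings, the total width is $2\pi/\ell$ modulo $2i$ and the monodromy is a power of the twist.

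For each representative $Z$, let $\pi$ be the first return permutation on the copies of its wall that occur around the punctures. Switch by $\pi$, as in \ref{switch}. Each stretch between two crossings becomes a cycle by itself, and it is regular. All the other edges remain regular.

Every component of the resulting piece contains a copy of the tag. Choose one in each component, and switch their closed walls by a cyclic permutation. The two sides of the closed wall are joined inside the tag, so the result is connected.

The edges that were open are framed by their marks, and the edges of the walls and tags have their fixed framings. Frame the other edges once and for all. Order the free faces according to a fixed representative of each port, and the matched faces once and for all, in the same way in all copies of a wall. The matchings and switches respect these data.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{proof} Choose $S$ so large that the given class comes from $H_3(\Lambda)$. Represent it by a closed oriented $3$-manifold $W$ and a homomorphism $\rho:\pi_1(W)\to\Lambda$. Since $G$ is $2$-connected, there is a continuous $\rho$-equivariant map $g:\widetilde W\to G$.

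Take the barycentric subdivision of a very fine triangulation of $W$. Its vertices have colours $c\in\{0,1,2,3\}$. Let $(X_0,\dots,X_3)$ be a positively ordered block with all lengths $\eps$. To each vertex $a$ of $\widetilde W$ assign, equivariantly, an element $x_a\in\Lambda$ close to $g(a)X_{c(a)}$.

Every tetrahedron of $W$ then gives a block with standard edges, positive in the order of the colours. All the blocks around an edge of $W$ occupy almost the same position. So we can choose one mark for this edge, half a turn away, which suits all of them.

Let $t_+$, resp.\ $t_-$, be the disjoint union of the blocks for which the order of the colours agrees, resp.\ disagrees, with the orientation of $W$. Each triangle of $W$ lies in one tetrahedron of each kind, and gives the same port in both. Hence $v(t_+)=v(t_-)$.

Theorem \ref{T2} and Proposition \ref{geom} give closed connected hyperbolic manifolds $M_\pm$, made of the blocks of $t_\pm$ and of a common complex $t^c$. Their holonomies lift to $\Lambda$. They contain the tag, so their invariant trace field is $k$.

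By \ref{class}, the difference of their classes is the sum of the chains of the blocks of $t_+$ minus the sum for $t_-$. Again by \ref{class}, this is the class of the manifold obtained by gluing these handlebodies as in $W$ and filling without twist. That manifold is the double of $W$ with a ball removed around each vertex. Its holonomy is $\rho$ on one half and trivial on the other. Filling in the separating spheres shows that its class is $\rho_*[W]$, up to a sign fixed by the orientation conventions. Exchanging $M_+$ and $M_-$ if necessary concludes the proof. \qed

\section{Examples}

By Borel's theorem \cite{Bo}, the volumes at the $r_2$ complex places embed $\mathcal B(k)$ modulo torsion as a lattice in $\R^{r_2}$. The construction also tells us which points of this lattice come from a single manifold, at least far out in a cone.

\begin{corollary}
There is a translate of a nonempty open cone in $\R^{r_2}$ in which every lattice point is the Bloch invariant of a closed connected hyperbolic $3$-manifold with invariant trace field $k$.
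\end{corollary}

\begin{proof}
The group $\mathcal B(k)$ is finitely generated, so we can fix $S$ such that $H_3(\Lambda)$ maps onto it. Switching along two tags adds fundamental classes. So the invariants of the connected manifolds containing the tag form a semigroup, and by \ref{proof} it generates the lattice.

Choose generators $\beta_1,\dots,\beta_r$ in this semigroup. There are finitely many lattice points of the form $\sum t_j\beta_j$ with $0\le t_j<1$. Adding a fixed large multiple of $\sum\beta_j$ moves all of them into the semigroup. The corresponding translate of the cone spanned by the $\beta_j$ has the required property.
\end{proof}

\subsection{Fields with one complex place} In this case the volumes of the elements of $\mathcal B(k)$ are the multiples of one number $v_k>0$. The corollary says that $nv_k$ is the volume of a closed connected hyperbolic $3$-manifold with invariant trace field $k$ for all but finitely many integers $n>0$.

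For instance, the sister of the figure-eight knot complement, studied in \cite{BFGKR}, is made of two regular ideal tetrahedra. Its volume $2.0298\ldots$ is the volume of the element $2[e^{i\pi/3}]$ of $\mathcal B(\Q(\sqrt{-3}))$. So every sufficiently large integer multiple of this number is the volume of a closed hyperbolic manifold with invariant trace field $\Q(\sqrt{-3})$. Our proof gives no practical bound on the exceptions.

\end{document}
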